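# Relative property (T) without linearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fernós proved that a finitely generated group acts with relative property (T) on an abelian group of finite nonzero rank if and only if it has a real linear representation with non-amenable Zariski closure. We show that every countable acylindrically hyperbolic group, linear or not, acts *faithfully* with relative property (T) on the free abelian group of countably infinite rank. In particular, all these groups have free ergodic rigid actions, which answers a question of Popa for this class. The proof combines a new criterion for relative property (T) with a Dehn filling theorem for group rings.

## 1. Introduction

The groups Γ and A below are countable and discrete. Call a ℤΓ-module A **rigid** if the pair (Γ⋉A, A) has relative property (T). Quotients and finite direct sums of rigid modules are rigid [F, Lemma 5.2]. A module that is rigid for a subgroup of Γ is rigid for Γ.

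### Previous results

Extending work of Burger and Valette, Fernós [F] proved that a finitely generated group Γ has a rigid module of finite nonzero ℚ-rank if and only if

> **(F)** there is a homomorphism Γ → SLₙ(ℝ) whose image has non-amenable real Zariski closure.

Her modules have the form ℤ[1/m]ᴺ. In [F, §9] she explains the interest of faithful modules and shows that they need not exist in finite rank.

In infinite rank, the basic examples are the EL₂(R)-modules R², for finitely generated rings R, due to Shalom [Sh] and Kassabov [K]. Cornulier and Tessera [CT] characterized rigid modules by invariant means.

A module A is rigid exactly when the dual action on (Â, Haar) is rigid in Popa's sense [P, Proposition 5.1]. Popa asked whether every non-amenable group has a free ergodic rigid action [P, Problem 5.10.2]. The most general existence results I know are the following.

* Gaboriau [G] constructed such actions for all non-amenable free products.
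* Bouljihad [B], building on work of Ioana and Shalom, constructed ergodic rigid actions of all finitely generated non-amenable linear groups in characteristic zero. They can be chosen free if the solvable radical is trivial. If (F) also holds, he obtained free ergodic rigid actions of Γ×ℤ.

These two results concern probability spaces and do not assert the existence of rigid modules.

### New results

A group is **acylindrically hyperbolic** if it has a non-elementary acylindrical action on a hyperbolic space [O]. Examples include all non-elementary hyperbolic and relatively hyperbolic groups, all non-amenable free products, mapping class groups of closed surfaces of positive genus, and Out(Fₙ) for n ≥ 2.

**Theorem A.** *Every countable acylindrically hyperbolic group Γ has a faithful action on A = ⊕_ℕ ℤ such that (Γ⋉A, A) has relative property (T) and every nonzero element of A has an infinite orbit.*

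Neither linearity nor finite generation is assumed. Combining Theorem A with Fernós's theorem extends the latter as follows.

**Corollary B.** *Let Γ be finitely generated. Suppose that Γ satisfies (F), or that a finite index subgroup of Γ has an acylindrically hyperbolic quotient. Then Γ has a nonzero torsion-free rigid module. This module can be chosen of finite rank if and only if (F) holds.*

**Corollary C.** *Let Γ be a countable acylindrically hyperbolic group.*

1. *For every countable group C, the conclusion of Theorem A holds for Γ×C.*
2. *Γ, and each such Γ×C, has a free ergodic rigid action by automorphisms of the torus 𝕋^ℕ.*
3. *For every prime p, Γ has a rigid module isomorphic to ⊕_ℕ ℤ/p.*
4. *If Γ has property (T), then so does the group Γ⋉A of Theorem A.*

Part 2 contains Gaboriau's existence theorem.

Here is an example outside all the earlier existence theorems. A free product of two finitely generated infinite simple groups has no nontrivial finite-dimensional representation, by Malcev's theorem. It has a common acylindrically hyperbolic quotient with an infinite hyperbolic Kazhdan group [MO, Theorem 1.1]. That quotient has no nontrivial finite-dimensional representation and is not a free product. It also shows that the rank in Theorem A cannot be made finite.

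Popa's question for arbitrary non-amenable groups is not settled here.

### Method

The module will be a quotient ring Λ of 𝒪Γ, where 𝒪 is an order in a number field. Section 2 gives a rigidity criterion for rings generated by finitely many roots of a suitable polynomial. Sections 3 and 4 show that such polynomial relations can be imposed on 𝒪Γ without collapsing Γ. Section 5 chooses the relations.

Section 4 is a linear analogue of group-theoretic Dehn filling (see [DGO]), in the spirit of Bergman's diamond lemma. It uses the exact projections of Bestvina, Bromberg, Fujiwara and Sisto [BBFS]. A different small cancellation theory, for quotients of free group algebras, was developed in [AKPR].

## 2. A criterion for relative property (T)

Fix integers k, d ≥ 1 and M > kd with M ≡ 3 (mod 4). Let u be a complex root of

$$P(T)=\prod_{n=1}^{M}(T^n-1)-T^{M(M+1)/4},$$

and put

$$\mathcal O=\mathbb Z[u],\qquad f(T)=\prod_{i=1}^{d}(T-u^i).$$

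**Lemma 2.1.**

(a) *No root of P has modulus 1. The elements u and uⁿ−1, for 1 ≤ n ≤ M, are units of 𝒪.*

(b) *Any d distinct powers of T are 𝒪-linearly independent in 𝒪[T^{±1}]/(f). They form a basis if their exponents lie in an interval of length M.*

*Proof.* (a) For z = e^{it} we have

$$z^{-M(M+1)/4}P(z)=\prod_{n=1}^M 2i\sin(nt/2)-1.$$

The product is purely imaginary because M is odd, so P(z) ≠ 0. Since P is monic with constant term −1, the element u is a unit. Hence ∏(uⁿ−1) is a unit, and so are its factors.

(b) By (a) and the Chinese remainder theorem, evaluation at u, …, u^d identifies the ring with 𝒪^d. The determinant of T^{n₁}, …, T^{n_d} is a unit times ∏_{i<j}(u^{n_j}−u^{n_i}). Now apply (a). ∎

**Theorem 2.2.** *Let Λ be an 𝒪-algebra generated by units s₁, …, s_k with f(s_j) = 0, and let G = ⟨s₁, …, s_k⟩ ≤ Λ^×. Suppose there is no unital ring homomorphism Λ → ℂ. Then Λ is a rigid G-module under left multiplication.*

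Step 1 below is inspired by the valuation arguments of [Sh, K]. Steps 2 and 3 adapt the Furstenberg–Burger argument on projective space.

*Proof.* Let Λ̂ = Hom(Λ, ℝ/ℤ), with right action (χλ)(x) = χ(λx). Suppose Λ is not rigid. By [CT, Theorem 1], there is a G-invariant mean m on the Borel subsets of Λ̂∖{0} that gives mass 1 to every punctured neighbourhood of 0.

**Step 1: a norm on characters.** For t ∈ ℝ/ℤ, let {t} be its representative in (−1/2, 1/2]. Fix a ℤ-basis Ω of 𝒪, and let |g| be word length in the s_j^{±1}. For 0 < η < 1 define

$$\|\chi\|=\max_{g\in G,\ \omega\in\Omega}\eta^{|g|}\,\bigl|\{\chi(\omega g)\}\bigr|.$$

This function is continuous and subadditive. It is positive for χ ≠ 0, since the elements ωg generate Λ additively. For such χ, the ratio ‖χg‖/‖χ‖ lies in [η^{|g|}, η^{−|g|}]. For c ∈ 𝒪 we have ‖χc‖ ≤ C_c‖χ‖, with C_c independent of η.

Lemma 2.1(b) therefore gives a constant C ≥ 1, independent of η, such that

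$$\|\chi s_j^n\|\le C\max_{z\in Z}\|\chi s_j^z\| \tag{1}$$

for all χ and j, all −1 ≤ n ≤ M, and all d-element sets Z ⊂ {0, …, M−1}. Fix η < 1/C and put

$$E_j=\{\chi\ne0:\ \max(\|\chi s_j\|,\|\chi s_j^{-1}\|)>C\|\chi\|\}.$$

For any χ, fewer than d exponents z ∈ {0, …, M−1} satisfy χs_j^z ∈ E_j. Otherwise, take a set Z of d such exponents and choose z ∈ Z maximizing ‖χs_j^z‖. Then (1), with n = z±1, contradicts χs_j^z ∈ E_j.

By invariance, m(E_j) ≤ d/M. So the complement E of ⋃E_j in Λ̂∖{0} has m(E) > 0.

If the maximum defining ‖χ‖ is attained at some g ≠ 1, let s be the first letter of a shortest word for g. Then ‖χs‖ ≥ η⁻¹‖χ‖, so χ ∉ E. Thus

$$\|\chi\|=\max_{\omega\in\Omega}|\{\chi(\omega)\}|\qquad(\chi\in E). \tag{2}$$

**Step 2: a measure on real functionals.** For χ ≠ 0 define ψ_χ ∈ ℝ^Λ by ψ_χ(x) = {χ(x)}/‖χ‖. Each x is an integer combination of elements ωg, so ψ_χ(x) is bounded independently of χ. Thus ψ is a Borel map into a compact metrizable product of intervals.

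Integrating continuous functions against ψ_*m defines a Borel probability measure ν. It satisfies ν(D) ≥ m(ψ⁻¹D) for every closed set D.

For fixed x and y, the equality ψ_χ(x+y) = ψ_χ(x)+ψ_χ(y) holds for χ near 0. So ν-almost every v is additive. By (2), ν{v ≠ 0} ≥ m(E) > 0.

Write (vg)(x) = v(gx). Applying the same construction to χ ↦ (ψ_χ, ψ_{χg}) gives a measure with both marginals equal to ν. It is supported on the closed set

$$\{(v,v'):\ v'=t\cdot vg\text{ for some }t\in[\eta^{|g|},\eta^{-|g|}]\}.$$

Consequently,

$$\nu(D)=\nu\{v:vg\in D\} \tag{3}$$

for every Borel set D ⊂ ℝ^Λ that is invariant under positive scalars.

**Step 3: a common eigenvector.** Extend each additive v linearly to Λ⊗_ℤℂ = ⊕_σ Λ_σ. Here σ runs over the embeddings 𝒪 → ℂ, and Λ_σ = Λ⊗_{𝒪,σ}ℂ. On Λ_σ, left multiplication by s_j is diagonalizable. Its eigenvalues are among the σ(u)^i, which have distinct moduli. Choose a countable eigenbasis.

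Let x and y be basis vectors with different eigenvalues. On the set where v(x)v(y) ≠ 0, consider the function log|v(x)/v(y)|. It is scale invariant, and v ↦ vs_j shifts it by a nonzero constant. By (3) and the finiteness of ν, this set is null.

Hence, for almost every v and all σ and j, the restriction of v to Λ_σ vanishes on all but at most one eigenspace of s_j. Choose such a v ≠ 0, and choose σ for which the restriction is nonzero.

Since the s_j generate Λ, each λ ∈ Λ has a scalar ε(λ) with v(λx) = ε(λ)v(x) for all x ∈ Λ_σ. Then ε: Λ → ℂ is a unital ring homomorphism, a contradiction. ∎

## 3. A family of subgroups with exact projections

In Sections 3 and 4 we assume:

> **(∗)** K is a central subgroup of Γ, and Γ̄ = Γ/K is acylindrically hyperbolic with no nontrivial finite normal subgroup.

We use the same letters for elements of Γ and their images in Γ̄. We use standard hyperbolic geometry as in [CDP]: stability of quasi-geodesics, their local-to-global principle, tree approximation, and projections to quasi-convex sets.

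### 3.1. Axes and admissible paths

By [O, Theorem 1.2] and [H, Corollary 5.7], there are a generating set Σ of Γ̄ with hyperbolic Cayley graph S, and loxodromic elements a, b, such that {⟨a⟩, ⟨b⟩} is hyperbolically embedded in (Γ̄, Σ).

The last condition includes the following property of the Cayley graph for Σ ⊔ ⟨a⟩ ⊔ ⟨b⟩. Only finitely many elements of ⟨a⟩ can be reached from 1 by paths of a given length that avoid the ⟨a⟩-labelled edges inside ⟨a⟩. The same holds for b.

Call the left cosets of ⟨a⟩ and ⟨b⟩ **axes**. Two points of one axis that are r-close in S to another axis are joined by a path of this kind, of length at most 2r+1. Hence

$$\operatorname{diam}(L\cap N_r(L'))\text{ is bounded in terms of }r,\text{ for all distinct axes }L,L'. \tag{4}$$

In particular ⟨a⟩ ∩ ⟨b⟩ = 1. Adding a and b to Σ changes the metric only up to bi-Lipschitz equivalence, so we assume a, b ∈ Σ.

Let N be a large integer. A **block** is a path labelled aⁿ or bⁿ, where the exponent n is a nonzero multiple of N. An **admissible path** is a sequence of blocks, alternately of types a and b, in which consecutive blocks are concatenated directly or joined by one edge.

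**Lemma 3.1.**

(a) *For large N, admissible paths are quasi-geodesics with constants independent of N.*

(b) *Given r, the following holds for large N. Suppose an admissible path P lies in the r-neighbourhood of an admissible path P′. Then the blocks of P other than the first and last have the same axes and exponents as a sequence of consecutive blocks of P′ or of its reverse.*

*Proof.* Here "bounded" means independently of N.

(a) A subpath of length at most N consists of at most two segments of distinct axes and at most one connecting edge. By (4), the Gromov product at the junction is bounded. Such subpaths are therefore uniform quasi-geodesics, and the local-to-global principle applies.

(b) A block β of P, on an axis L, is at bounded Hausdorff distance from a subpath of P′. By (4), each block of P′ that is not on L meets this subpath in a piece of bounded length. For large N, no such block is contained in the subpath. So, apart from bounded pieces at its ends, the subpath lies in a single block β′ on L.

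If β₁ and β₂ are consecutive, then β′₁ and β′₂ have different types and come boundedly close to each other along P′. They are therefore consecutive, and their junction is boundedly close to that of β₁ and β₂.

Thus the two endpoints of an interior block β are boundedly close to the two endpoints of β′. In particular, the blocks β′ occur monotonically along P′. Orient P′ accordingly. The exponents of β and β′ are then multiples of N with bounded difference, so they are equal. ∎

### 3.2. The subgroups

Lift a and b to Γ. Let x₁, x₂, … list the full preimage of Σ, with repetitions allowed. These elements generate Γ. Put x_{i,1} = x_i and x_{i,2} = x_{i,3} = 1. For i ≥ 1 and e ∈ {1, 2, 3} define

$$w_{i,e}=a^{eN}b^N\,x_{i,e}\;\underbrace{a^{4N}b^N(a^Nb^N)^{3i+e}a^{5N}}_{\text{core}}\;b^{eN}. \tag{5}$$

Placing each generator once inside a long word is a familiar small cancellation device; compare [H, MO]. Set

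$$H_0=1,\qquad H_a=\langle a\rangle,\qquad H_b=\langle b\rangle,\qquad H_i=\langle w_{i,1},w_{i,2},w_{i,3}\rangle\quad(i\geq1).$$

Take a reduced word in the three generators of H_i, and merge adjacent blocks of the same type at the junctions between letters. The merged exponents are ±N or ±2N. So the result labels an admissible path in which all cores survive.

By Lemma 3.1(a), H_i is free on its three generators and maps injectively to Γ̄. Its image H̄_i meets every ball of S in a finite set.

Let 𝐘 be the disjoint union of the coset spaces Γ̄/H̄_j, over all **types** j ∈ {a, b, 0, 1, 2, …}. For Y ∈ 𝐘, let Q_Y be the set of vertices on geodesics with both ends in Y.

By tree approximation, every geodesic with ends in Q_Y lies uniformly close to one with ends in Y. In particular, the sets Q_Y are uniformly quasi-convex. The Hausdorff distance between Y and Q_Y is finite and depends only on the type of Y.

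There is a constant κ > 0, depending only on S, with the following property. Let p′, q′ be nearest points of Q_Y to vertices p, q, and suppose dist(p′,q′) > κ. Then every geodesic [p,q] has vertices within κ of p′ and of q′, and

$$\operatorname{dist}(p,q)\ge \operatorname{dist}(p,p')+\operatorname{dist}(p',q')-\kappa. \tag{6}$$

Let π_Y(X) be the set of all nearest points of Q_Y to points of Q_X.

**Lemma 3.2.** *For large N, there are constants D_j such that diam π_Y(X) ≤ D_j for every Y of type j and every X ≠ Y.*

The bound may depend on the type of Y, but it does not depend on the type of X.

*Proof.* If X or Y is a point, the diameter is at most κ. Otherwise, let p′, q′ ∈ π_Y(X) be more than κ apart. Both points are uniformly close to one geodesic with ends in Y, and to one geodesic with ends in X.

Replace these geodesics by paths P and P′ with the same ends, using axis segments or the admissible paths above. We obtain subpaths of P and P′ at Hausdorff distance at most r, with ends r-close to p′ and q′. By Lemma 3.1(a), r is independent of N and of the types. Take N large for this r. It remains to bound the length of the subpaths.

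If X and Y are both axes, use (4).

Suppose exactly one is an axis. By (4), two consecutive blocks cannot both lie in its r-neighbourhood. Our blocks have length at most 5N, which gives a bound.

Finally, let Y and X have types i, i′ ≥ 1. If the subpath of P is long enough in terms of i, it contains the core of a letter w_{i,e}^{±1} and one further block on each side. Reversing P if necessary, assume the letter is positive. By Lemma 3.1(b), the same sequence of core blocks occurs, on the same axes, in P′ or its reverse.

The blocks a^{4N} and a^{5N} occur only at the beginning and end of the core of a positive letter. Counting the blocks between them shows that the corresponding letter for X is also w_{i,e}. In particular i′ = i.

The axes of the first two core blocks meet in a single vertex. This vertex equals both yv and xv, where y ∈ Y, x ∈ X and v = a^{eN}b^N x_{i,e}a^{4N}. Thus x = y, and so X = Y, a contradiction. ∎

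Fix such an N. Enlarge D_j so that it also bounds the Hausdorff distance between Y and Q_Y for Y of type j.

### 3.3. Exact projections

We use the following result.

**Theorem** ([BBFS, Theorem 4.1 and Lemma 4.13]). *Let {Q_Y} be metric spaces, with nonempty subsets π_Y(X) ⊂ Q_Y of diameter at most 1 for X ≠ Y. Put d^π_Y(X,Z) = diam(π_Y(X) ∪ π_Y(Z)). Assume:*

* *for distinct X, Y, Z, the numbers d^π_Y(X,Z) and d^π_X(Y,Z) are not both greater than 1;*
* *for all X, Z, only finitely many Y have d^π_Y(X,Z) > 1.*

*Then there are nonempty sets π′_Y(X) ⊂ N₁(π_Y(X)) such that diam(π′_Y(X) ∪ π′_Y(Z)) > 11 implies π′_Z(X) = π′_Z(Y). They are equivariant under any group preserving the original data.*

**Proposition 3.3.** *There are integer-valued metrics ρ_Y on the cosets Y ∈ 𝐘, with finite balls, and points q_Y(X) ∈ Y for X ≠ Y, all Γ-equivariant, such that the numbers d_Y(X,Z) = ρ_Y(q_Y(X), q_Y(Z)) satisfy:*

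* **(E1)** *if d_Y(X,Z) ≥ 2, then q_Z(X) = q_Z(Y);*
* **(E2)** *for all X, Z, only finitely many Y have d_Y(X,Z) ≥ 2.*

*Proof.* For Y of type j, give Q_Y the metric dist/θ_j, where θ_j = 3D_j + 8κ. The projections then have diameter at most 1. If d^π_Y(X,Z) > 1, then

$$\operatorname{dist}(p',q')>D_j+8\kappa\quad\text{for all }p'\in\pi_Y(X),\ q'\in\pi_Y(Z). \tag{7}$$

For the first hypothesis, take z ∈ Q_Z, with nearest points x ∈ Q_X and y ∈ Q_Y. If d^π_Y(X,Z) > 1, then (6) and (7) give dist(z,x) > dist(z,y). If d^π_X(Y,Z) > 1, they give the opposite strict inequality.

For the second, fix a geodesic from Q_X to Q_Z. For each Y with d^π_Y(X,Z) > 1, choose vertices p, q on it within κ of points p′, q′ as in (7).

Suppose some Y′ ≠ Y gave the same pair (p,q). Then Q_{Y′} would have points within 2κ of p′ and q′. Their projections to Q_Y would lie within 4κ of p′ and q′, giving diam π_Y(Y′) > D_j in S. This is impossible. So Y is determined by (p,q), and there are finitely many such Y.

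We thus obtain sets π′_Y(X). The group Γ̄ acts freely on the pairs (Y, π′_Y(X)). Indeed, a stabilizer is a subgroup of a conjugate of H̄_j with a bounded orbit, so it is finite and hence trivial.

We can therefore choose q_Y(X) ∈ Y equivariantly, depending only on this pair, within rescaled distance 1 of π′_Y(X). Put ρ_Y = ⌈dist/(13θ_j)⌉. If d_Y(X,Z) ≥ 2, then diam(π′_Y(X) ∪ π′_Y(Z)) > 11 and d^π_Y(X,Z) > 1. This gives (E1) and (E2). ∎

## 4. Dehn filling in the group ring

In this section 𝒪 is any commutative domain. Let H be a group and B ⊂ H a finite set. Call a two-sided ideal I of 𝒪H **B-deep** if:

* **(D1)** I ∩ 𝒪B = 0, and 𝒪H/(I + 𝒪B) is a free 𝒪-module;
* **(D2)** no element of H∖B lies in I + 𝒪B.

Both conditions persist when B is replaced by hBh′, for h, h′ ∈ H.

For each type j ≠ 0, let B_j ⊂ H_j ≅ H̄_j be the closed ball of radius 6 about 1, for the metric of Proposition 3.3.

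**Theorem 4.1.** *For each j ≠ 0, let I_j be a B_j-deep ideal of 𝒪H_j. Let J be the two-sided ideal of 𝒪Γ that they generate. Then Λ = 𝒪Γ/J is a free 𝒪-module of countably infinite rank, and Γ → Λ^× is injective.*

### 4.1. A length function

Put φ(t) = min(5, max(t−2, 0)), and define

$$\ell(X,Z)=\sum_{Y\ne X,Z}\varphi(d_Y(X,Z)),\qquad \mathcal L(X,Z)=\{Y\ne X,Z:\ d_Y(X,Z)\ge7\}.$$

Both are finite by (E2). The next two lemmas are variants of the arguments about standard paths in [BBFS, §§2–3].

**Lemma 4.2.** *For Y ≠ X, Z we have*

$$\ell(X,Z)\le\ell(X,Y)+\ell(Y,Z)+5,$$

*with equality if and only if Y ∈ 𝓛(X,Z). In that case 𝓛(X,Z) = 𝓛(X,Y) ⊔ {Y} ⊔ 𝓛(Y,Z).*

The inequality also holds, trivially, when Y ∈ {X, Z}.

*Proof.* Suppose first that d_Y(X,Z) ≥ 3. For V ∉ {X,Y,Z}, one of d_Y(X,V) and d_Y(V,Z) is at least 2. By (E1),

$$q_V(Y)\in\{q_V(X),q_V(Z)\}. \tag{8}$$

So one of d_V(X,Y) and d_V(Y,Z) is zero, and the other equals d_V(X,Z). Also d_Z(X,Y) = d_X(Y,Z) = 0. Hence

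$$\ell(X,Z)=\ell(X,Y)+\ell(Y,Z)+\varphi(d_Y(X,Z)),$$

and all assertions follow in this case.

Now suppose d_Y(X,Z) ≤ 2. Call V ∉ {X,Y,Z} *exceptional* if

$$\varphi(d_V(X,Z))>\varphi(d_V(X,Y))+\varphi(d_V(Y,Z)).$$

The excess is at most 2, because φ(s+t) ≤ φ(s)+φ(t)+2. It suffices to show that there are at most two exceptional elements, since the total excess is then at most 4.

An exceptional V has d_V(X,Z) ≥ 3 and q_V(Y) ∉ {q_V(X), q_V(Z)}. It satisfies d_V(X,Y) ≥ 2 or d_V(Y,Z) ≥ 2.

Suppose that distinct exceptional V and V′ both satisfy the first alternative. The argument for (8) gives q_{V′}(V) ∈ {q_{V′}(X), q_{V′}(Z)}. If q_{V′}(V) = q_{V′}(Z), then (E1) gives q_V(V′) = q_V(X). So, after exchanging V and V′ if necessary, q_{V′}(V) = q_{V′}(X).

Then d_{V′}(V,Y) and d_{V′}(V,Z) are both at least 2. By (E1), q_V(Y) = q_V(V′) = q_V(Z), a contradiction. The second alternative is symmetric. ∎

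A **chain** is a sequence (Y₀, …, Y_{n+1}), with n ≥ 0, such that

* Y_i ∈ 𝓛(Y_{i−1}, Y_{i+1}) for 1 ≤ i ≤ n;
* 𝓛(Y_i, Y_{i+1}) = ∅ for 0 ≤ i ≤ n.

**Lemma 4.3.** *Any X, Z ∈ 𝐘 are joined by a unique chain. Its interior terms are the elements of 𝓛(X,Z), and*

$$\ell(X,Z)=\sum_{i=0}^n\ell(Y_i,Y_{i+1})+5n.$$

*Proof.* Consider a chain with n ≥ 1. Induction on |i−j|, using (E1), shows that its terms are distinct and that

$$q_{Y_i}(Y_j)=q_{Y_i}(Y_{i-1})\ \ (j<i),\qquad q_{Y_i}(Y_j)=q_{Y_i}(Y_{i+1})\ \ (j>i). \tag{9}$$

Repeated use of Lemma 4.2 identifies the interior terms and gives the formula. Their order is determined, since j < i exactly when q_{Y_i}(Y_j) = q_{Y_i}(X).

For existence, induct on |𝓛(X,Z)|. If this set is empty, take (X,Z). Otherwise choose Y in it, and concatenate the chains from X to Y and from Y to Z. By (9), the result satisfies the chain condition at Y. ∎

### 4.2. Cells

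For Y = γH̄_j with j ≠ 0, put R_Y = γH_jγ⁻¹ ≤ Γ and I_Y = γI_jγ⁻¹. These are well defined because K is central and I_j is two-sided. The infinite group R_Y acts simply transitively on the coset Y.

Let o ∈ 𝐘 be the one-point coset {1}, and write ℓ(g) = ℓ(o, go).

Given g ∈ Γ, let (Y₀, …, Y_{n+1}) be the chain from o to go. For 1 ≤ i ≤ n put

$$R_i=R_{Y_i},\qquad F_i=\{h\in R_i:\ d_{Y_i}(Y_{i-1},hY_{i+1})\le6\}.$$

After conjugating R_i to the corresponding H_j, the set F_i becomes a two-sided translate of B_j. So I_{Y_i} is F_i-deep.

For any h_i ∈ R_i, put p₀ = 1 and p_i = h₁⋯h_i. Put Y′₀ = o and Y′_i = p_{i−1}Y_i for 1 ≤ i ≤ n+1. This sequence ends at p_n g o. Since h_i fixes Y_i,

$$(Y'_i,Y'_{i+1})=p_i(Y_i,Y_{i+1}),\qquad (Y'_{i-1},Y'_i,Y'_{i+1})=p_{i-1}(Y_{i-1},Y_i,h_iY_{i+1}).$$

This has two consequences.

* **(C1)** If h_i ∉ F_i for all i, then (Y′_i) is the chain of h₁⋯h_n g, and ℓ(h₁⋯h_n g) = ℓ(g).
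* **(C2)** If h_i ∈ F_i for some i, then ℓ(h₁⋯h_n g) < ℓ(g).

For (C2), delete Y′_i from the sequence using the strict inequality of Lemma 4.2. Then delete the other interior terms using the weak inequality.

Define the **cell** of g by

$$c(g)=\{h_1\cdots h_n g:\ h_i\in R_i\setminus F_i\}.$$

It contains g, and it equals {g} when n = 0.

The parametrization of a cell is injective. Indeed, the product determines the chain (Y′_i). Once h₁, …, h_{i−1} are known, the chain determines h_iY_{i+1}, hence h_i q_{Y_i}(Y_{i+1}), and hence h_i.

The cells partition Γ. To see this, let g′ = h₁⋯h_n g ∈ c(g). The groups attached to its chain are p_{i−1}R_i p_{i−1}⁻¹. For t_i ∈ R_i we have

$$\Bigl(\prod_{i=1}^n p_{i-1}t_ip_{i-1}^{-1}\Bigr)g'=(t_1h_1)\cdots(t_nh_n)g.$$

The conditions defining c(g′) become t_i h_i ∉ F_i. Thus c(g′) = c(g).

### 4.3. Proof of Theorem 4.1

For each cell c, choose a representative g_c, with its data n, Y_i, R_i, F_i. Write ℓ(c) = ℓ(g_c). By (D1), we can choose free modules W_i with

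$$\mathcal OR_i=\mathcal OF_i\oplus U_i,\qquad U_i=W_i\oplus I_{Y_i}.$$

Write h* for the U_i-component of h ∈ R_i. Define

$$\mu_c:\bigotimes_{i=1}^n\mathcal OR_i\to\mathcal O\Gamma,\qquad r_1\otimes\cdots\otimes r_n\mapsto r_1\cdots r_n g_c.$$

For n = 0, the tensor product is 𝒪.

Each U_i projects isomorphically onto 𝒪[R_i∖F_i]. By (C1) and (C2), μ_c therefore maps ⊗U_i isomorphically onto 𝒪[c], modulo group elements of length less than ℓ(c). Induction on m gives

$$\mathcal O[\{g:\ell(g)\le m\}]=\bigoplus_{\ell(c)\le m}\mu_c\Bigl(\bigotimes_i U_i\Bigr), \tag{10}$$

with μ_c injective on ⊗U_i.

Write ⊗U_i = (⊗W_i) ⊕ N_c, where N_c is the sum of the summands having at least one factor I_{Y_i}. Put J′ = ⊕_c μ_c(N_c). Clearly J′ ⊂ J.

**Claim: J = J′.** The ideal J is spanned by the elements rg with r ∈ I_Y and g ∈ Γ. Define the *level* of the pair (Y,g) to be the maximum of ℓ on R_Y g.

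By Lemma 4.2, the level is ℓ(o,Y)+ℓ(Y,go)+5. It is attained at precisely those g′ ∈ R_Y g with Y ∈ 𝓛(o, g′o). Such g′ exist because R_Y is infinite and ρ_Y has finite balls.

We show that rg ∈ J′ by induction on the level. Since I_Y is an ideal of 𝒪R_Y, we may assume that g attains the maximum. Write g = h₁⋯h_n g_c in its cell c. Then the level is ℓ(c), and Y = p_{i−1}Y_i for some i. Hence

$$rg=\mu_c(h_1\otimes\cdots\otimes r'\otimes\cdots\otimes h_n),\qquad r'=p_{i-1}^{-1}rp_{i-1}h_i\in I_{Y_i},$$

with r′ in position i. Replacing every h_j, for j ≠ i, by h*_j produces an element of J′.

Since h_j − h*_j ∈ 𝒪F_j, the difference is a linear combination of elements

$$t_1\cdots t_{i-1}\,r'\,t_{i+1}\cdots t_n g_c,$$

where t_j ∈ R_j and at least one t_j lies in F_j. Each such element has the form r″g″ with r″ ∈ I_{Y″}, where Y″ = t₁⋯t_{i−1}Y_i and

$$R_{Y''}g''=t_1\cdots t_{i-1}R_i\,t_{i+1}\cdots t_n g_c.$$

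By (C2), the level of (Y″, g″) is less than ℓ(c). The claim follows by induction.

We conclude that

$$\Lambda\cong\bigoplus_c\ \bigotimes_{i}W_i. \tag{11}$$

This is a free 𝒪-module. Each W_i is nonzero by (D2), so every cell contributes a nonzero summand.

There are infinitely many cells. Given g, choose Y ∉ 𝓛(o,go) of nonzero type. The level of (Y,g) exceeds ℓ(g), so ℓ is unbounded.

Finally, let g = h₁⋯h_n g_c lie in the cell c. By (C2) and (10), its c-component in (11) is the tensor product of the W_i-components of the h_i. This is nonzero, by (D2) and because 𝒪 is a domain. On the other hand, c(1) = {1}, and 1 has no component in any other cell. So g ≠ 1 in Γ implies g ≠ 1 in Λ. ∎

## 5. Proof of Theorem A

We first construct deep ideals that eliminate one generator of a free group.

**Lemma 5.1.** *Let H be free on w₁, w₂, w₃, and let B ⊂ H be finite and nonempty. There is a B-deep ideal I of ℤH such that:*

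(a) *ℤH/I is spanned by the image of H′ = ⟨w₂, w₃⟩;*

(b) *every unital ring homomorphism ℤH/I → ℂ sends w₂ to a root of unity.*

*Proof.* Choose a retraction τ: H → H′ that is injective on B. Its existence is classical: send w₁ to a high power of an element of H′ that commutes with none of the nontrivial H′-syllables occurring in B⁻¹B. Choose a finite quotient Φ of H′ in which τ(B) embeds.

Identify w₂ and w₃ with two members of a free basis x, w₂, w₃ of a rank three free subgroup of SL₂(ℤ). Let D = |B|, and let Sym^D: SL₂(ℤ) → M_{D+1}(ℤ) be the symmetric power representation. Let R be the image of

$$\mathbb ZH'\longrightarrow\mathbb Z\Phi\times M_{D+1}(\mathbb Z).$$

The group H′ is Zariski dense in SL₂. By Burnside's theorem, ℚH′ therefore surjects onto the simple algebra M_{D+1}(ℚ). The kernel of ℚH′ → ℚΦ has nonzero image there, since Sym^D is faithful on H′, so this kernel also surjects. Hence R has finite index, say m, in ℤΦ × M_{D+1}(ℤ).

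Choose n ≥ 1 with xⁿ ≡ 1 (mod m). Embed H in SL₂(ℤ) by sending w₁ to τ(w₁)xⁿ, and map H to Φ through τ. This extends the map above to ℤH. Let I be the kernel of the extension.

The images of w₁^{±1} and τ(w₁)^{±1} differ by elements of 0 × mM_{D+1}(ℤ) ⊂ R. So ℤH/I = R, which proves (a).

A homomorphism R → ℂ extends to ℚΦ × M_{D+1}(ℚ) and kills the matrix factor. This proves (b).

The composite ℤB → R → ℤΦ is a split injection of abelian groups, so ℤB → R is one too. This proves (D1).

For (D2), take any D+1 distinct elements h₀, …, h_D of H ⊂ SL₂(ℤ). No two are proportional, since H is torsion-free. So there is v ∈ ℚ² for which the vectors h_i v are pairwise non-proportional. Their D-th powers are linearly independent in Sym^D(ℚ²), by the Vandermonde determinant. Thus h₀, …, h_D are linearly independent in R, which gives (D2). ∎

**Proposition 5.2.** *If Γ satisfies (∗), then it embeds in the unit group of a ring Λ whose additive group is ⊕_ℕ ℤ. Under left multiplication, Λ is a rigid Γ-module in which every nonzero element has an infinite orbit.*

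*Proof.* Carry out the construction of Section 3. This fixes the sets B_j. Choose d so that B_a and B_b each lie in a set of d−1 consecutive powers of the corresponding generator. Take 𝒪 and f as in Section 2, with k = 2.

Put I_a = (f(a)) and I_b = (f(b)). These ideals are deep by Lemma 2.1(b). For i ≥ 1, apply Lemma 5.1 to H_i and B_i, and tensor the resulting ideal with 𝒪 to get I_i. Conditions (D1) and (D2) are preserved.

Let Λ be the ring given by Theorem 4.1. Then Γ embeds in Λ^×. Since 𝒪 is a free ℤ-module of finite rank, Λ ≅ ⊕_ℕ ℤ.

Let Λ₀ be the 𝒪-span of ⟨a,b⟩ in Λ. It contains w_{i,2}^{±1} and w_{i,3}^{±1}. By Lemma 5.1(a) it contains w_{i,1}^{±1}, and then by (5) it contains x_i^{±1}. Thus Λ₀ = Λ. Since f(0) is a unit, a and b generate Λ as an 𝒪-algebra.

Suppose ε: Λ → ℂ is a unital ring homomorphism. Since f(a) = f(b) = 0, both ε(a) and ε(b) are positive powers of ε(u). The word w_{1,2} is positive in a and b, so ε(w_{1,2}) is also a positive power of ε(u). Its modulus is not 1, by Lemma 2.1(a). This contradicts Lemma 5.1(b).

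By Theorem 2.2, Λ is rigid for ⟨a,b⟩, and hence for Γ.

If λ ∈ Λ has a finite orbit, then (aⁿ−1)λ = 0 for some n ≥ 1. The polynomials Tⁿ−1 and f have no common root, so their resultant is a nonzero element of 𝒪 that annihilates λ. Hence λ = 0. ∎

*Proof of Theorem A.* An acylindrically hyperbolic group Γ has a maximal finite normal subgroup K(Γ) [DGO, Theorem 2.24]. The quotient Γ/K(Γ) is again acylindrically hyperbolic [H, §5], as are the finite index subgroups of Γ.

Let Γ₀ be the centralizer of K(Γ). It is normal and of finite index in Γ. The group K(Γ₀) is normal in Γ, so it lies in K(Γ) and is therefore central in Γ₀. Thus Γ₀ satisfies (∗).

Take Λ for Γ₀ from Proposition 5.2, and put A = ℤΓ ⊗_{ℤΓ₀} Λ. As a Γ₀-module, A is a finite direct sum of twists of Λ by automorphisms of Γ₀. So A is isomorphic to ⊕_ℕ ℤ, is rigid, and has no nonzero element with finite orbit.

The subgroup Γ₀ acts faithfully, and every element outside Γ₀ permutes the summands nontrivially. So Γ acts faithfully. ∎

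## 6. Proofs of the corollaries

*Proof of Corollary B.* The assertions involving (F) are Fernós's theorem. In the other case, pass to the normal core of the finite index subgroup; it still has an acylindrically hyperbolic quotient. Apply Theorem A to that quotient and pull the module back. The pullback is rigid by the mean criterion [CT, Theorem 1]. Now induce to Γ as above. ∎

*Proof of Corollary C.* (1) Embed C in a nontrivial finitely generated group C₀. By [DGO, Theorem 8.1], every finitely generated group is hyperbolically embedded in some quotient of Γ. Apply this to C₀ ∗ ℤ.

The resulting quotient Γ₁ either equals C₀ ∗ ℤ or contains it as a proper infinite hyperbolically embedded subgroup. In both cases Γ₁ is acylindrically hyperbolic [O, Theorem 1.2]. The group C₀ ∗ ℤ has no nontrivial finite normal subgroup, so C embeds in Γ₂ = Γ₁/K(Γ₁).

Let Λ be the ring of Proposition 5.2 for Γ₂. Let Γ act on Λ by left multiplication through Γ₂, and let c ∈ C act by right multiplication by c⁻¹. Let A be the module of Theorem A for Γ, with C acting trivially. Then A ⊕ Λ is a faithful (Γ×C)-module. The other two properties already hold for the action of Γ.

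(2) Let A be the module from Theorem A or from (1). Its dual is 𝕋^ℕ. The dual action is rigid by [P, Proposition 5.1]. It is ergodic because nonzero elements of A have infinite orbits.

For g ≠ 1, choose x ∈ A with gx − x ≠ 0. Every character fixed by g vanishes on gx − x. This element has infinite order, so those characters form a Haar-null set. Thus the action is essentially free.

(3) Take A/pA.

(4) Property (T) for Γ, together with relative property (T) for (Γ⋉A, A), gives property (T) for Γ⋉A. ∎
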